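# Positive Factorizations and Quadratic Equations in Mapping Class Groups

Claude

*Autonomous unpublished manuscript*

## Summary

This text is about factorizations in the mapping class group of a compact oriented surface. We show that a solvable orientable quadratic equation over such a group has a solution of polynomial length. One can therefore decide whether a mapping class is a product of a given number of positive Dehn twists.

In particular, quasipositivity is decidable in every braid group. So is positivity on surfaces of genus zero and one, and so is Stein fillability for open books with a given planar page. All these problems lie in NP.

### Organization of the text

Chapter 1 states the main theorem. Chapter 2 collects what we need about subsurface projections, and Chapter 3 is a combinatorial digression on labelled surfaces. In Chapter 4 we shorten solutions in a single curve graph. Chapter 5 does this for all subsurfaces, from the largest down to the annuli, and proves the theorem. The applications are in Chapter 6.

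## 1 Introduction

### 1.1 Products of twists

Suppose someone hands us a mapping class and claims that it is *positive*, that is, a product of right-handed Dehn twists. If this is true, they can convince us by drawing the curves. If it is false, we may try ever longer curves without knowing when to stop, even when we know how many twists are needed.

Graf asked in his thesis whether tête-à-tête twists are positive [Gr]. Portilla Cuadrado has since given an affirmative answer for pseudo-periodic classes with positive twisting [PC]. Behind this question lies the general problem of recognizing positive classes.

Its best-known instance concerns braids. A braid is *quasipositive* if it is a product of conjugates of the standard generator $\sigma_1$. Rudolph introduced these braids in 1983 as boundaries of complex curves [Ru], and Orevkov has related them to the topology of real plane curves [Or1]. Orevkov also found recognition algorithms for three strands [Or2], for exponent sum two [Or3], and for four strands with exponent sum three [Or4]. To our knowledge, the problem was open for every number of strands from four on.

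### 1.2 Quadratic equations

Let $\Sigma$ be a compact connected oriented surface, possibly with marked points. Its mapping class group $G=\mathrm{Mod}(\Sigma)$ fixes the boundary pointwise and may permute the marked points. We fix a finite generating set and write $|g|$ for word length.

A *quadratic equation* is an equation $W=1$, where $W$ is a word in unknowns and in *coefficients* from $G$, and each unknown occurs once with exponent $+1$ and once with exponent $-1$. (We consider only this orientable kind.) The typical example is
$$[a_1,b_1]\cdots[a_h,b_h]\;x_1c_1x_1^{-1}\cdots x_nc_nx_n^{-1}\,\phi^{-1}=1 .$$
The *size* of the equation is the length of $W$ with the coefficients spelled out in the generators.

**Theorem 1.1.** *For every $\Sigma$ there is a constant $c$ such that every solvable quadratic equation of size $s\geq2$ over $\mathrm{Mod}(\Sigma)$ has a solution in which all unknowns have word length at most $s^c$.*

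The number of unknowns is not fixed. With a single unknown we have the conjugacy problem, where a linear bound is due to Masur and Minsky for pseudo-Anosov classes [MM2] and to Tao in general [Ta].

For hyperbolic groups, quadratic equations were solved by Ol'shanskii [Ol]; see [KMTV] for polynomial bounds. The cutting and pasting in Chapter 4 is in this tradition. Bowditch [Bo2] and Dahmani and Fujiwara [DF] shortened actions on the curve graph to prove finiteness for purely pseudo-Anosov surface subgroups.

In our situation the curve graph of $\Sigma$ is not enough, since a solution can be short there and still very long inside subsurfaces. The main new observation is that the long pieces in subsurfaces of a given complexity satisfy quadratic equations of their own. These live on an auxiliary surface, and short solutions of them can be substituted back.

### 1.3 Conventions

Constants, polynomials and the notation $O(\cdot)$ may depend on $\Sigma$ and on the generating set, but never on the equation.

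Multiplying an unknown by a central element, such as a twist about a component of $\partial\Sigma$, does not affect an equation. If $\Sigma$ is a sphere with at most three holes and marked points, $G$ is finite modulo such twists and there is nothing to prove. The closed torus has the same group as the torus with one marked point. We exclude these surfaces from now on.

## 2 Properties of subsurface projections

### 2.1 Domains

A *domain* is the isotopy class of a connected essential subsurface $Y\subseteq\Sigma$ of one of two kinds. Either $Y$ is an annulus around an essential nonperipheral curve, and then its *level* is $0$. Or $Y$ has genus $g$ and $p$ boundary components and marked points in total, and its level $3g-3+p$ is positive. Let $\xi$ be the level of $\Sigma$.

We write $\partial Y$ for the multicurve of boundary curves of $Y$ that are not peripheral in $\Sigma$. A multicurve *cuts* $Y$ if it cannot be isotoped off $Y$. Two different domains are disjoint, or nested, or they *overlap*, which means that the boundary of each cuts the other. An annulus around a boundary curve of $Y$ counts as disjoint from $Y$. Different domains of the same level are never nested.

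Each domain has a curve graph $\mathcal C(Y)$. Every complete marking $\nu$, and every multicurve $\nu$ that cuts $Y$, has a projection $\pi_Y(\nu)\subset\mathcal C(Y)$, and this construction is $G$-equivariant. Put
$$d_Y(\nu,\nu')=\operatorname{diam}\big(\pi_Y(\nu)\cup\pi_Y(\nu')\big).$$

Fix a complete marking $\mu$. There are constants $B$ and $K\geq3B$ with the following properties. The second is Behrstock's inequality [Be], and the others are due to Masur and Minsky [MM2]; see also [BKMM].

**(P1)** Projections of markings and multicurves have diameter at most $B$, and $d_Y(\mu,g\mu)\leq B(|g|+1)$.

**(P2)** If $Y$ and $Z$ overlap and $\nu$ projects to both, then $d_Y(\nu,\partial Z)\leq B$ or $d_Z(\nu,\partial Y)\leq B$.

**(P3)** Let $Y\subsetneq Z$, and let $\nu,\nu'$ be markings with $d_Y(\nu,\nu')>B$. Then every geodesic from $\pi_Z(\nu)$ to $\pi_Z(\nu')$ has a vertex that does not cut $Y$, and $d_Z(\nu,\partial Y)\leq d_Z(\nu,\nu')+B$.

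**(P4)** Modulo twists about $\partial\Sigma$, the word length of $g$ is $O\big(1+\sum d_Y(\mu,g\mu)\big)$, where only the terms greater than $K$ are summed.

**(P5)** An annulus $Y$ has a signed twisting number $\tau_Y(\nu,\nu')\in\mathbb Z$. Up to errors of at most $B$, it is $G$-invariant and additive, has absolute value $d_Y(\nu,\nu')$, and grows by $k$ when $\nu'$ is twisted $k$ times about $Y$.

**(P6)** Let $Z$ be disjoint from $Y$ and of at least the same level. Then a class supported in $Y$ moves the points of $\mathcal C(Z)$ by at most $B$.

We call $Y$ *large* for a pair of markings $(\nu,\nu')$ if $d_Y(\nu,\nu')>K$. The next two lemmas are standard consequences of this theory.

**Lemma 2.1.** *If $d_Z(\nu,\nu')\leq L$ for all $Z$ of level greater than $\ell$, then at most $(3L+3)^\xi$ domains of level $\ell$ are large.*

*Proof.* Let $Z$ have level greater than $\ell$, and choose a geodesic as in (P3). A large domain $Y\subsetneq Z$ is the annulus around a vertex $v$ of this geodesic, or lies in a component of $Z\smallsetminus v$. So it lies in one of at most $3(L+1)$ proper subdomains of $Z$. Start with $Z=\Sigma$ and repeat. ∎

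For overlapping domains that are large for $(\nu,\nu')$, write $Y\prec Z$ if $d_Y(\nu,\partial Z)>B$.

**Lemma 2.2.** *Exactly one of $Y\prec Z$ and $Z\prec Y$ holds. If $Y\prec Z$, then*
$$d_Z(\nu,\partial Y)\leq B\quad\text{and}\quad d_Y(\nu',\partial Z)\leq B .$$
*Exchanging $\nu$ and $\nu'$ reverses the relation. On the large domains of one level, it is a partial order.*

*Proof.* If $Y\prec Z$, then (P2) gives $d_Z(\nu,\partial Y)\leq B$. Hence $d_Z(\nu',\partial Y)>B$, and (P2) gives $d_Y(\nu',\partial Z)\leq B$. If $Y\not\prec Z$, then $d_Y(\nu',\partial Z)>B$, and the same reasoning from the other end shows $Z\prec Y$.

For transitivity, let $Y\prec Z\prec X$. Then $d_Z(\partial Y,\partial X)>K-2B\geq B$. So $\partial Y$ and $\partial X$ intersect, and $Y$ overlaps $X$. By (P2), $d_Y(\partial X,\partial Z)\leq B$. Thus $d_Y(\nu',\partial X)\leq2B$, and $d_Y(\nu,\partial X)>B$. ∎

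A *list* for $(\nu,\nu')$ is an enumeration $Y_1,\dots,Y_r$ of the large domains of a given level, in an order that extends $\prec$.

### 2.2 The chord diagram of a triangle

Put three markings at the corners of a triangle, and write a list of level $\ell$ along each side. Join any two occurrences of the same domain by a chord. Each chord connects two different sides, so it cuts off a corner.

**Lemma 2.3.** *If chords of two different domains cross, these domains are disjoint.*

*Proof.* Assume that the domains $Y$ and $Z$ overlap. Suppose first that both chords cut off the same corner $\nu_0$. On either side at $\nu_0$, the domain $Y$ is nearer to $\nu_0$ than $Z$ precisely when $d_Y(\nu_0,\partial Z)>B$. So the chords do not cross.

Now let the chord of $Y$ cut off $\nu_0$, and that of $Z$ cut off $\nu_1$. If they cross, then $Z\prec Y$ for $(\nu_0,\nu_1)$, so $d_Y(\nu_0,\partial Z)\leq B$ and $d_Z(\nu_1,\partial Y)\leq B$. But $Y$ is large for $(\nu_0,\nu_2)$, and $Z$ is large for $(\nu_1,\nu_2)$. Hence $d_Y(\nu_2,\partial Z)$ and $d_Z(\nu_2,\partial Y)$ both exceed $B$, which contradicts (P2). ∎

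### 2.3 Correcting one level

**Lemma 2.4.** *Let $L\geq K$, and assume $d_Z(\nu,\nu')\leq L$ for all $Z$ of level greater than $\ell$. Let $Y_1,\dots,Y_r$ be a list of level $\ell$, and let $u_i$ be supported in $Y_i$ with $d_{Y_i}(\nu,u_i\nu')\leq M$. Then*
$$d_Z(\nu,\;u_1\cdots u_r\,\nu')=O\big((r+1)(L+M)\big)$$
*for all $Z$ of level at least $\ell$.*

*Proof.* Consider tuples $m$ that assign a bounded set $m(Z)\subset\mathcal C(Z)$ to each domain of level at least $\ell$. The group $G$ acts on them and preserves the distance $\sup_Z\operatorname{diam}(m(Z)\cup m'(Z))$. Let $m_0$ and $m_\infty$ be the tuples of projections of $\nu$ and $\nu'$. For $1\leq i\leq r$, put
$$m_i(Z)=\begin{cases}\pi_Z(\nu')&\text{if }Z=Y_i,\\ \pi_Z(\partial Y_i)&\text{if }\partial Y_i\text{ cuts }Z,\\ m_{i-1}(Z)&\text{if }Z\text{ is disjoint from }Y_i.\end{cases}$$
There is no other case, because $Z$ cannot lie properly inside $Y_i$.

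By Lemma 2.2, $m_i(Y_j)$ is within $B$ of the projection of $\nu$ for $i<j$, and within $B$ of that of $\nu'$ for $i\geq j$.

If $Z$ is not in the list, then $d_Z(\nu,\nu')\leq L$. Whenever $\partial Y_i$ cuts $Z$, we get $d_Z(\nu,\partial Y_i)\leq L+B$. For $Y_i\subsetneq Z$ this is (P3). If the two domains overlap, one of $\nu,\nu'$ is more than $B$ away from $\partial Z$ in $\mathcal C(Y_i)$, and (P2) applies. So all $m_i(Z)$ are within $L+B$ of $\pi_Z(\nu)$.

It follows that $m_r$ is within $O(L)$ of $m_\infty$, and that $m_{i-1}$ and $m_i$ differ by $O(L)$ in every coordinate except $Y_i$. In those coordinates $u_im_i$ and $m_i$ differ by $O(1)$, because $u_i$ preserves $\partial Y_i$ and because of (P6). In the coordinate $Y_i$, the distance from $m_{i-1}$ to $u_im_i$ is at most $B+M$. Hence consecutive terms of
$$m_0,\quad u_1m_1,\quad u_1u_2m_2,\quad\dots,\quad u_1\cdots u_rm_r,\quad u_1\cdots u_rm_\infty$$
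are at distance $O(L+M)$. ∎

## 3 Labelled surfaces

In this chapter, $S$ is an auxiliary compact connected oriented surface with nonempty boundary. Each boundary component carries at least one distinguished point, called a *corner*. Let $n\geq2$ bound the genus and the number of corners.

A *labelling* of $S$ is a homomorphism from the groupoid of homotopy classes of paths between corners to some group. $\mathrm{Mod}(S)$ acts on labellings by precomposition, without changing the labels of boundary arcs.

A *cut system* is a set of arcs between corners, with disjoint interiors, that cuts $S$ into a disk. Every path between corners is a word in these arcs and the boundary arcs. Two cut systems are *close* if each can be written in the other by words of length polynomial in $n$. We will only chain this relation a bounded number of times.

An arc that crosses a cut system $k$ times is a word of length $O(n(k+1))$ in it. Conversely, a word of length $k$ can be drawn with $O(nk)$ crossings, and geodesics realize all minimal crossing numbers at once. So closeness is equivalent to a polynomial number of crossings, and it need only be checked in one direction.

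Matoušek, Sedgwick, Tancer and Wagner have shown that two systems of $m$ and $m'$ arcs, each disjoint except at endpoints, can be made to cross only $O((m+m')^4)$ times. This is done by applying to one of them a homeomorphism that fixes the boundary, and the bound does not depend on the surface [MSTW]. We need a version that respects labellings.

**Proposition 3.1.** *Fix a finite group $Q$. Let $A,A'$ be cut systems, and let $\lambda,\lambda'$ be $Q$-valued labellings in the same orbit. Then there is $f\in\mathrm{Mod}(S)$ such that $\lambda'=\lambda\circ f$ and $f(A)$ is close to $A'$. The polynomial depends only on $Q$.*

*Proof.* A *standard* cut system is a sequence of *items* based at one corner $*$. An item is either a *handle* $(a,b)$, with *value* $[a,b]$, or a *hole*, which is an arc $x$ leading to another boundary loop $z$, with value $xzx^{-1}$. The product of the values is the boundary loop at $*$.

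Neighbouring items can be exchanged if one of them, which we may choose, is conjugated by the value of the other or by its inverse. For a hole, this means multiplying $x$ on the left. Two standard systems with the same sequence of handles and holes differ by a mapping class.

By [MSTW], we may assume that $A=A'$ is standard, with the handles first. Call $f$ *short* if $f(A)$ is close to $A$. A bounded number of times, we may replace $A$ by a close system, or compose $\lambda$ or $\lambda'$ with a short class. Put $q=|Q|$.

*Handles.* Any $2q$ consecutive handles can be replaced by handles of the same subsurface, one of which has trivial labels. This is a pigeonhole argument of Dunfield and Thurston [DT].

Indeed, with $q$ or more handles, two partial products of the loops $a_i$ have the same label. If the products are taken in the appropriate order, their quotient is a nonseparating simple loop with trivial label. We use it as a new $a_1$. Repeating this gives $q+1$ handles whose $a_i$ have trivial labels, and two of their $b_i$ have equal labels. On these two handles the labelling has cyclic image, so a change of symplectic basis makes one of them trivial. Finitely many mapping classes suffice for all labellings of $2q$ handles.

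Call all handles active at first. In one round, divide the active handles into groups of $2q$, with a remainder. Produce a trivial handle in each group, and retire it by conjugating it past the active ones.

Each round multiplies the word lengths of the active handles by a constant. A retired handle is longer by a factor $O(n)$, but is never touched again. After $O(\log n)$ rounds, fewer than $2q$ active handles are left, so the resulting class is short. Doing this for $\lambda$ and for $\lambda'$, we may assume that all but the first $2q$ handles are trivial for both.

*Holes.* The *type* of a hole is $(\lambda(x),\lambda'(x),\lambda(z))$; note that $\lambda(z)=\lambda'(z)$. A *bunch* consists of $q$ consecutive holes of one type. Its total value has trivial label for both labellings.

Suppose that at least $q^4$ holes are still loose, that is, not in a bunch. For each, consider the type it would have after being conjugated past all loose holes to its right. Some $q$ of these types agree. Moving the corresponding holes in this way, the leftmost first, creates a bunch. Loose holes keep their original arcs, so all words have length $O(n)$, however often we repeat this.

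Call trivial handles and bunches *units*. After moving the trivial handles to the right, we have a *core* of boundedly many items, followed by units. The units can be permuted at will, by words of length $O(n)$ and without changing any label. Add to the core one bunch of each type that occurs. The loops of the core then realize all of $\Gamma=\lambda(\pi_1(S,*))$.

*Matching the units.* Since $\lambda$ and $\lambda'$ are in one orbit, $\lambda'(x)\lambda(x)^{-1}$ lies in $\Gamma$ for every hole. Gather all remaining bunches of one type next to the core. They fill a subsurface whose outer boundary has trivial label. Push this subsurface around a loop of bounded length in the core whose label is $\lambda'(x)\lambda(x)^{-1}$.

The push is a short class. With the right direction, it changes $\lambda(x)$ into $\lambda'(x)$ for these holes and changes no other label. There are at most $q^3$ types, so we may assume that $\lambda$ and $\lambda'$ agree on all units.

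*Matching the core.* There are finitely many possibilities for the core with its two labellings, and finitely many kinds of labelled units, say $t$. For a given core, let $E\subseteq\mathbb N^t$ consist of those numbers of units for which the two labellings of the resulting surface lie in one orbit. By Dickson's lemma, $E$ has finitely many minimal elements.

Our surface gives an element of $E$, which dominates a minimal one. Move the corresponding units next to the core. A class from a fixed finite list, supported on the core and these units, now takes $\lambda$ to $\lambda'$. ∎

## 4 Equations in one curve graph

Let $Y$ be a domain of positive level, regarded as an abstract surface with parameterized boundary. Only finitely many such surfaces occur. We use the following groups:

- $H$ is the group of mapping classes of $Y$ that respect the parameterizations, but may permute boundary components and marked points.
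- $N$ is the normal subgroup that permutes nothing, and $Q=H/N$ is finite. Elements of $N$ extend by the identity to $\Sigma$.
- $T$ is generated by the boundary twists and is central in $N$.
- $\bar H=H/T$ has finite index in the mapping class group of the punctured surface.

The graph $\mathcal C(Y)$ is hyperbolic, and the translation lengths of pseudo-Anosov classes on it have a positive lower bound [MM1]. The action of $\bar H$ is acylindrical [Bo1]: for each $\varepsilon$ there are $R_0,M_0$ such that at most $M_0$ elements move each of two given points at distance at least $R_0$ by at most $\varepsilon$. In level one, $\mathcal C(Y)$ is the Farey graph, where these facts are classical.

Fix a vertex $o$. Let $\|\cdot\|$ be word length in $H$ for the infinite generating set $\{g: d(o,go)\leq r_0\}$, with $r_0$ large. The Cayley graph is quasi-isometric to $\mathcal C(Y)$ via $g\mapsto go$, and hence hyperbolic.

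We also use the barycentres of Durham, Minsky and Sisto [DMS]. To each set $F\subset\bar H$ of bounded cardinality, they assign an element $b(F)\in\bar H$ such that $b(gF)$ and $gb(F)$ are at bounded distance with respect to a *finite* generating set. The barycentre lies in the hierarchical hull of $F$. In particular, $b(F)o$ is at bounded distance from a geodesic between two points of $Fo$.

### 4.1 Short conjugators

**Lemma 4.1.** *Let $u,x\in H$ and $v=xux^{-1}$, with $\|u\|,\|v\|\leq D$ and $D\geq1$. Then there is $x^*\in xN$ such that $x^*u(x^*)^{-1}=v$ and $\|x^*\|=O(D)$.*

*Proof.* The element $u$ moves both $o$ and $x^{-1}o$ by $O(D)$. We distinguish the Nielsen–Thurston types of its image $\bar u\in\bar H$.

*Pseudo-Anosov.* A bounded power $w$ of $u$ lies in $N$ and has translation length large compared with the hyperbolicity constant. So $w$ has a uniform quasi-axis, and it moves a point at distance $d$ from this axis by at least $2d-O(1)$. Thus $o$ and $x^{-1}o$ are within $O(D)$ of the axis, along which $w$ translates by $O(D)$. Some $w^io$ is then within $O(D)$ of $x^{-1}o$. Put $x^*=xw^i$.

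*Reducible of infinite order.* A bounded power $w$ of $u$ fixes a vertex $a$. Let $y$ be $o$ or $x^{-1}o$. Choose $R_0,M_0$ for a number $\varepsilon$ that bounds the thinness of triangles. The elements $1,w,\dots,w^{M_0}$ are distinct in $\bar H$, fix $a$, and move $y$ by $O(D)$.

If $d(a,y)$ were larger than a suitable multiple of $D$, all of them would move the point of $[a,y]$ at distance $R_0$ from $a$ by at most $\varepsilon$. This contradicts acylindricity. So $o$ and $x^{-1}o$ are within $O(D)$ of $a$, and we can take $x^*=x$.

*Periodic.* The order of $\bar u$ is bounded. Let $b,b'\in H$ be lifts of the barycentres of $\langle\bar u\rangle$ and $\langle\bar v\rangle$. Then $\|b\|,\|b'\|=O(D)$, and the images of $b^{-1}ub$ and $b'^{-1}vb'$ lie in a fixed finite subset of $\bar H$. After replacing $x$ by $b'^{-1}xb$, we may assume that $\bar u$ and $\bar v$ lie in this subset.

The centralizer $C_N(u)$ depends only on $\bar u$, since $T$ is central in $N$. Let $P\leq N$ consist of the elements that commute with $u$ modulo $T$. The map $w\mapsto uwu^{-1}w^{-1}$ is a homomorphism $P\to T$.

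Write $T$ additively, with $u$ acting by conjugation, and let $k$ be the order of $\bar u$. As $u^k$ centralizes $N$, the image of this homomorphism is killed by $1+u+\dots+u^{k-1}$. The kernel of that operator contains $(u-1)T$ with finite index. The preimage of $(u-1)T$ is $T\,C_N(u)$, which therefore has finite index in $P$.

So the elements of $H$ that conjugate $\bar u$ to $\bar v$ form finitely many left cosets of $T\,C_N(u)$. Hence $x=x_0tw$, with $x_0$ from a fixed finite set, $t\in T$ and $w\in C_N(u)$. Since $t$ fixes $o$, the element $x^*=xw^{-1}$ has bounded length. ∎

### 4.2 Short solutions

Let a set of $n$ indices be divided into cyclically ordered *blocks*, and let $j\mapsto j'$ be an involution of this set without fixed points. Given coefficients $z_j\in H$, consider the system
$$y_{j'}=y_j^{-1}\ \text{ for all }j,\qquad\prod_{j\in P}y_jz_j=1\ \text{ for all blocks }P.\tag{1}$$

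**Proposition 4.2.** *If $(y_j)$ solves (1) and all $\|z_j\|\leq D$, then there is a solution with $y_j^*\in y_jN$ and with $\|y_j^*\|$ bounded by a polynomial in $n$ and $D$.*

*Proof.* Take a polygon for each block, with sides alternately marked $y_j$ and $z_j$. Glue side $y_j$ to side $y_{j'}$, reversing the direction. We get an oriented surface $S$ whose boundary consists of the $z$-sides. Treating components separately, we assume that $S$ is connected. Solutions of (1) are the same as $H$-valued labellings of $S$ with boundary labels $z_j$. Let $\lambda$ be the given one.

A *diagram* is a graph in $S$ that meets $\partial S$ only in vertices at corners, and that cuts $S$ into one disk. Its oriented edges are labelled by elements of $H$ such that the word around the disk, including the $z_j$, has product $1$. A diagram defines a labelling of $S$. We call it *admissible* if the reduction of this labelling to $Q$ lies in the $\mathrm{Mod}(S)$-orbit of the reduction of $\lambda$.

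Erasing some of the $y$-sides gives an admissible diagram. Choose one for which the sum of the lengths $\|\cdot\|$ of the edge labels is minimal. Interior vertices of valence one or two can be removed at no cost. By the Euler characteristic, $O(n)$ edges remain.

*All edges are short.* Let an edge $e$ have label $x$, of length $l$. Write $x_t$ for the prefix of length $t$ of a geodesic word for $x$. The word around the disk has the form
$$x\,U\,x^{-1}\,V .$$
It gives a geodesic polygon with $O(n)$ sides in the Cayley graph, where we use the same geodesic word for both sides of each edge. Call the two sides that come from our edge $e^+$ and $e^-$.

By hyperbolicity, there is an integer $R=O(n+D)$ such that every point $x_t$ of $e^+$ is within $R$ of a point $p$ on another side. We can take $p$ to be a vertex of the Cayley graph, and an endpoint of its side if that is a $z$-side.

Let $R<t<l-R$. Subdivide the diagram at the places corresponding to $x_t$ and $p$, and join them across the disk by a new edge labelled $x_t^{-1}p$. This adds at most $R$ to the total length and divides the disk into two. We can return to one disk, with the same labelling of $S$, by erasing any segment of $e$ that has different disks on its two sides.

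If $p$ is not interior to $e^-$, then $e^-$ lies on one of the disks, and we can erase the part of $e$ whose $e^+$-side lies on the other. That part is longer than $R$, contrary to minimality.

So $p$ is interior to $e^-$, say $p=V^{-1}x_{t'}$. Since $e^+$ and $e^-$ run in opposite directions, we can now erase the segment between $t$ and $t'$. Minimality gives $|t-t'|\leq R$, and thus
$$\|x_t^{-1}Vx_t\|\leq2R\qquad\text{for }R<t<l-R .$$

Suppose $l\geq2R+2$. Taking $t=R+1$ and $t=l-R-1$, we find $\|U\|,\|V\|\leq4R+2$. By Lemma 4.1, we can replace $x$ by an element of $xN$ of length $O(R)$ without changing $xUx^{-1}$. The new diagram is admissible. Hence $l=O(R)$ in all cases.

*Back to the original arcs.* Let $\lambda_1$ be the labelling of the minimal diagram. Contract a forest that joins the interior vertices to corners. This gives a cut system $A'$ whose labels have polynomial length.

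Let $A$ be a cut system consisting of $y$-sides. By Proposition 3.1, there is $f$ such that $f(A)$ is close to $A'$, and such that $\lambda_1\circ f$ and $\lambda$ agree modulo $N$. Every $y$-side is a word of length $O(n)$ in $A$ and the boundary arcs. So $\lambda_1\circ f$ is the required solution. ∎

## 5 Descending through the subsurfaces

Take a solvable quadratic equation of size $s$ over $G$. Write its unknowns and coefficients around a polygon, adding trivial coefficients if there are fewer than three sides. Triangulate the polygon and regard the diagonals as new unknowns. We obtain $O(s)$ triangles, each with an equation $x_1x_2x_3=1$. Every unknown still occurs on exactly two sides, with opposite exponents.

Let $L$ be at least $K$, at least the number of triangles, and at least $d_Y(\mu,g\mu)$ for all coefficients $g$ and all domains $Y$. By (P1), this is possible with $L=O(s)$.

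**Proposition 5.1.** *Suppose that a solution satisfies $d_Z(\mu,x\mu)\leq L$ for all unknowns $x$ and all $Z$ of level greater than $\ell$. Then there is a solution for which these distances are bounded by a polynomial in $L$ for all $Z$ of level at least $\ell$.*

*Proof.* For each unknown $x$, choose a list $Y_1,\dots,Y_r$ of level $\ell$ for $(\mu,x\mu)$. By Lemma 2.1, $r$ is polynomially bounded. We will replace $x$ by
$$x^*=u_1\cdots u_r\,x,$$
with *corrections* $u_i$ supported in $Y_i$. The inverse then has the same form,
$$(x^*)^{-1}=(x^{-1}u_r^{-1}x)\cdots(x^{-1}u_1^{-1}x)\,x^{-1},$$
with respect to the list $x^{-1}Y_r,\dots,x^{-1}Y_1$ for $(\mu,x^{-1}\mu)$.

*Occurrences and blocks.* Put the markings $\mu$, $x_1\mu$, $x_1x_2\mu$ at the corners of a triangle. Along each side that carries an unknown or its inverse, write the corresponding list, translated by the prefix $1$, $x_1$ or $x_1x_2$. Call the entries *occurrences*.

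From now on, $j$ runs over the occurrences in all triangles. Their number is polynomial in $L$. Each has a domain $Y_j$, and lies on a side that runs from a marking $\nu_j^-$ to a marking $\nu_j^+$. Let $v_j$ be its correction, conjugated by the prefix, so that $v_j$ is supported in $Y_j$.

Each occurrence $j$ has a partner $j'$ on the other side that carries the same unknown. If these sides are labelled $x$ and $x^{-1}$, with prefixes $g$ and $g'$, put $h_j=g'x^{-1}g^{-1}$. Then $h_jY_j=Y_{j'}$ and $h_j\nu_j^\pm=\nu_{j'}^\mp$.

A *block* is the set of all occurrences of one domain in one triangle, in cyclic order. We look for classes $v_j$ such that

1. $v_{j'}=h_jv_j^{-1}h_j^{-1}$ for all $j$;
2. the ordered product of the $v_j$ over each block is trivial;
3. $d_{Y_j}(\nu_j^-,v_j\nu_j^+)$ is polynomially bounded in $L$.

*These conditions suffice.* Condition 1 says precisely that the $v_j$ come from corrections of the unknowns. In each triangle, the product of the new labels is the product of all its $v_j$, in the order in which they are written, times $x_1x_2x_3=1$.

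In this product, choose a block whose first and last occurrences are closest together. Any other block with an occurrence between these two also has one outside, so the two blocks have crossing chords. By Lemma 2.3, their domains are disjoint and their corrections commute. We can therefore gather the factors of the chosen block and cancel them by condition 2. Repeating this with the remaining blocks shows that the whole product is trivial.

So the $x^*$ form a solution. Condition 3 and Lemma 2.4 give the required bound.

It remains to find the $v_j$. Let $k$ follow $j$ cyclically in a block with domain $Y$. Between $\nu_j^+$ and $\nu_k^-$ there are at most two sides of the triangle. Each of them carries a coefficient, or else $Y$ is not large for it. Hence
$$d_Y(\nu_j^+,\nu_k^-)\leq2L.\tag{2}$$

*Positive level.* Treat each diffeomorphism type of domain separately, and identify the domain of each block with a model $Y$ as in Chapter 4. Each $h_j$ then induces an element of $H$, which we also call $h_j$. It is determined up to $T$, which affects neither its action on $\mathcal C(Y)$ nor its action on $N$ by conjugation.

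For one occurrence $j$ of each pair, choose $\alpha_j,\beta_j\in H$ that send $o$ to within bounded distance of the projections of $\nu_j^-$ and $\nu_j^+$, respectively. For the partner, put $\alpha_{j'}=h_j\beta_j$ and $\beta_{j'}=h_j\alpha_j$. These have the same property. With $k$ following $j$, define
$$y_j=\alpha_j^{-1}\beta_j,\qquad z_j=\beta_j^{-1}\alpha_k .$$
Then $y_{j'}=y_j^{-1}$, and the product over each block telescopes. So we have a solution of the system (1), and $\|z_j\|=O(L)$ by (2).

Take $y_j^*\in y_jN$ from Proposition 4.2, and put
$$v_j=\alpha_jy_j^*\beta_j^{-1}\in N .$$
Condition 1 follows from $y_{j'}^*=(y_j^*)^{-1}$. The product of the $v_j$ over a block is conjugate to $\prod y_j^*z_j=1$, which is condition 2. Finally, $d(\alpha_jo,v_j\beta_jo)=d(o,y_j^*o)$ gives condition 3.

*Level zero.* For one occurrence of each pair, put $\tau_j=\tau_{Y_j}(\nu_j^-,\nu_j^+)$, and put $\tau_{j'}=-\tau_j$. This is an integer flow on the graph whose vertices are the blocks and whose edges are the pairs. By (2) and (P5), its divergence at each vertex is $O(L)$.

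Add an integer flow $(k_j)$ without divergence such that the sum is supported on a spanning forest. On a forest, each value of a flow is a sum of divergences. So all $|\tau_j+k_j|$ are polynomially bounded. Let $v_j$ be the $k_j$-th power of the Dehn twist about $Y_j$. Conditions 1 and 2 hold because $(k_j)$ is a flow without divergence, and condition 3 follows from (P5). ∎

*Proof of Theorem 1.1.* For $\ell=\xi$, the hypothesis of Proposition 5.1 is empty, so we can start with any solution. Apply the proposition for $\ell=\xi,\xi-1,\dots,0$, enlarging $L$ each time. The number of steps depends only on $\Sigma$. We end with a solution for which all $d_Y(\mu,x\mu)$ are polynomially bounded in $s$.

By Lemma 2.1, each unknown then has polynomially many large domains. By (P4), it has polynomial word length modulo twists about $\partial\Sigma$. These twists are central, so we can drop them from the unknowns of the original equation. ∎

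## 6 Decision problems

Throughout this chapter, $\Sigma$ is fixed and mapping classes are given as words. The word problem in $G$ can be solved in polynomial time [Mo]. So Theorem 1.1 gives:

**Corollary 6.1.** *Solvability of quadratic equations over $\mathrm{Mod}(\Sigma)$ is decidable, and lies in NP.* ∎

*Remark.* For the four-holed sphere, $G$ is the product of a free group of rank two with $\mathbb Z^4$. There the problem is NP-hard by [KLMT].

### 6.1 Factorizations of given length

There are finitely many conjugacy classes of Dehn twists on $\Sigma$. Running through all choices of classes for the factors, we get:

**Corollary 6.2.** *Given $\phi\in\mathrm{Mod}(\Sigma)$ and $h,n\geq0$, one can decide whether $\phi$ is a product of $h$ commutators and $n$ positive Dehn twists, and find such a factorization if there is one.* ∎

In particular, commutator length is computable. For each fibre genus, one can decide whether there is a relatively minimal Lefschetz fibration with given base genus and given number of critical points. The same argument applies to any finite set of conjugacy classes. For example, it computes the least number of trefoil twists and their inverses needed to write a mapping class of a closed surface of genus at least three, where these twists generate [Gr].

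### 6.2 Positivity

**Corollary 6.3.** *For every $m$, quasipositivity of braids on $m$ strands is decidable, and lies in NP.*

*Proof.* The braid group is the mapping class group of a disk with $m$ marked points. The number of factors must be the exponent sum $e\leq|\beta|$ of the braid $\beta$. So we have to solve $x_1\sigma_1x_1^{-1}\cdots x_e\sigma_1x_e^{-1}=\beta$. ∎

**Corollary 6.4.** *Let $\Sigma$ have genus zero or one, nonempty boundary and no marked points. Then positivity in $\mathrm{Mod}(\Sigma)$ is decidable, and lies in NP.*

*Proof.* In genus zero, capping off all but two boundary components gives a homomorphism to the group $\mathbb Z$ of the annulus. In genus one, capping off all but one gives a homomorphism to the braid group on three strands, which we follow by the exponent sum.

Add these homomorphisms over all choices. The sum is at least $1$ on the positive twist about any curve that does not bound a disk. So a positive factorization of $\phi$ has $O(|\phi|)$ nontrivial factors, and Theorem 1.1 applies. ∎

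Wendl proved that the contact structure of a planar open book is Stein fillable if and only if it is strongly fillable, and if and only if the monodromy is positive [We]. Hence:

**Corollary 6.5.** *For each planar page, one can decide from the monodromy whether the contact structure of an open book is Stein fillable. This problem lies in NP.* ∎

Two things are left open. First, we have one algorithm for each surface. It depends on the constant $c$, which we have not computed. Second, in higher genus a single class can have arbitrarily long positive factorizations [BMV]. There, Corollary 6.2 decides positivity only for each given number of twists. It reduces the unrestricted problem to the following:

*Question.* In genus at least two, is the length of a shortest positive factorization of a positive class $\phi$ bounded by a computable function of $|\phi|$?
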